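\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newcommand{\db}{\bar\partial}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}

\title{Hypoellipticity without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\C^n$ be a smoothly bounded domain and let $P$ be a boundary point at which Kohn's algorithm of multiplier ideals terminates. If $\Omega$ is pseudoconvex, this gives a subelliptic estimate for the $\db$-Neumann problem. Otherwise there may be no gain of derivatives at all. We prove that the algorithm still controls local regularity, with no assumption on the signs of the Levi form. In every degree, $\Box+1$ is hypoelliptic near $P$ and loses no derivatives. The operator $\Box$ itself is hypoelliptic as soon as it satisfies an \emph{a priori} estimate with a finite loss, however large. The same holds for $\Box_b$ and for all involutive systems. For arbitrary complex vector fields we obtain the hypoellipticity of $\sum X_j^*X_j+1$, and of $\sum X_j^*X_j$ when two brackets suffice to span. The algorithm terminates for generic domains and for generic vector fields. As an application we construct domains on which the $\db$-Neumann problem for $(0,1)$-forms is hypoelliptic and loses arbitrarily many derivatives.
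\end{abstract}

\section{Introduction}

Our subject is local regularity for operators which satisfy no estimate with a gain. An operator $E$ is \emph{hypoelliptic} near $P$ if, on open subsets of some neighborhood of $P$, $u$ is smooth whenever $Eu$ is. It \emph{loses at most $\ell$ derivatives} at $P$ if, for $s\ge0$, $u\in H^s$ near $P$ whenever $Eu\in H^{s+\ell}$ near $P$. For a boundary problem these terms refer to regularity up to the boundary, for $u$ in the domain of the operator.

H\"ormander [Ho2] proved that $E=\sum X_j^*X_j$ is subelliptic when the $X_j$ are real and satisfy the bracket condition. Siu asked what happens for complex vector fields. Kohn [K4] showed that subellipticity persists if one bracket suffices. With more brackets he found operators which are hypoelliptic and lose any prescribed number of derivatives. Christ [Ch] showed that hypoellipticity can already fail with two brackets. Further results with loss concern operators with a symplectic characteristic manifold or of a special form (see [PP], [BDKT]), and further conditions for subellipticity are given in [AHNP]. The obstacle to a general theory, as Kohn explains, is localization. The commutator of $X_j$ with a cutoff function has order zero, and an estimate without gain cannot absorb it.

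The same obstacle appears in the problem from which Siu's question came. Let $\Omega=\{r<0\}\subset\C^n$, $n\ge2$, be smoothly bounded, and fix any smooth hermitian metric. Let $\Box$ be the self-adjoint operator on $(0,q)$-forms associated with
$$
Q(u,u)=\|\db u\|^2+\|\db^*u\|^2 .
$$
Local regularity follows from subelliptic estimates [KN]. These hold under condition $Z(q)$ (see [Ho1], [FK]), on pseudoconvex domains of finite type ([K1], [C]), and under related partial convexity conditions [KZ]. Weaker estimates have been used on pseudoconvex domains ([K2], [K3], [BPZ]). Stein [St] found that $\Box_b+\mu$, $\mu\neq0$, on the Heisenberg group is hypoelliptic with neither gain nor loss. The low spectrum of $\Box_b$ is also understood microlocally where the Levi form is nondegenerate [HM]. All these results restrict the signs or the rank of the Levi form. Here we allow its signature to change in an arbitrary way, and keep only the algebraic condition of [K1].

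The \emph{real radical} of an ideal $I$ of germs of smooth functions consists of the germs $g$ with $|g|^M\le|f|$ for some integer $M$ and some $f\in I$.

\begin{defin}[Kohn]
Let $L_1,\dots,L_{n-1}$ be a basis of the tangential $(0,1)$ vector fields near $P\in b\Omega$, and let $(c_{jl})$ be the Levi matrix. Define ideals of germs at $P$ of functions on $b\Omega$ as follows. Set $I_0=(0)$. Let $I_{k+1}$ be the real radical of the ideal generated by $I_k$ and by the determinants of order $n-1$ each of whose columns is either a column of $(c_{jl})$ or a vector $(L_jg)_j$ with $g\in I_k$. Then $P$ has \emph{finite ideal type} if $1\in I_k$ for some $k$.
\end{defin}

We extend this to complex vector fields $X_j=\sum_k a_{jk}\partial_{x_k}$, $1\le j\le m$, on an open subset of $\R^n$. Put
$$
p_j=\sum_k a_{jk}\xi_k,\qquad H_j=X_j-\sum_k\frac{\partial p_j}{\partial x_k}\frac{\partial}{\partial\xi_k}.
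$$

\begin{defin}
In the ring of germs at $(P,\xi)$ let $I_0$ be the real radical of $(p_1,\dots,p_m)$. Let $I_{k+1}$ be the real radical of the ideal generated by $I_k$ and all $\det(H_jg_l)$ with $g_1,\dots,g_m\in I_k$. The vector fields have \emph{finite ideal type} at $P$ if for every $\xi\ne0$ we have $1\in I_k$ for some $k$.
\end{defin}

Both conditions are open in $P$ and are unchanged by a change of basis. We write $\tn{\ }_s$ for the tangential Sobolev norm in boundary coordinates $(x,r)$. These are our main results.

\begin{theorem}
Let $P\in b\Omega$ have finite ideal type, and let $0\le q\le n$.
\begin{enumerate}
\item[{\rm(a)}] The operator $\Box+1$ is hypoelliptic near $P$ and loses no derivatives.
\item[{\rm(b)}] If $u\in\Dom\Box$ and $\Box u$ is smooth near $P$, then so are $\db u$ and $\db^*u$.
\item[{\rm(c)}] Suppose that for some $\nu\ge0$
\begin{equation}\label{loss}
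\tn{u}_{-\nu}^2\le CQ(u,u)
\end{equation}
for all smooth $(0,q)$-forms $u\in\Dom\db^*$ supported near $P$. Then $\Box$ is hypoelliptic near $P$ and loses at most $2\nu$ derivatives.
\end{enumerate}
\end{theorem}

Part (b) implies that a form in $\Dom\db$ and in the range of $\db^*$ is smooth near $P$ whenever its $\db$ is: write it as $\db^*u$ with $\db u=0$. Hence the canonical solution is locally regular whenever $\db$ has closed range.

A subbundle $\mathcal V$ of the complexified tangent bundle with $[\mathcal V,\mathcal V]\subset\mathcal V$ defines a complex $d$ on the sections of $\Lambda^q\mathcal V^*$. A hermitian metric and a volume form then define $\Box=dd^*+d^*d$. This includes $\Box_b$ on abstract CR manifolds of any codimension.

\begin{theorem}
If a local basis of $\mathcal V$ has finite ideal type at $P$, then {\rm(a)}, {\rm(b)} and {\rm(c)} hold for the complex $d$, in every degree and for all distributions $u$. In \eqref{loss} the norm is now the ordinary Sobolev norm.
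\end{theorem}

\begin{theorem}
Let $X_1,\dots,X_m$ be any complex vector fields of finite ideal type at $P$, and let $E=\sum X_j^*X_j$. Then $E+1$ is hypoelliptic near $P$ and loses no derivatives. The same is true of $E$ if the $X_i$, $[X_i,X_j]$ and $[[X_i,X_j],X_k]$ span at $P$.
\end{theorem}

\begin{theorem}
The smoothly bounded domains in $\C^n$ which have finite ideal type at every boundary point contain a set which is open and dense in the $C^\infty$ topology. For all $m$ and $n$ the same holds, in the Whitney topology, for $m$-tuples of complex vector fields on an open subset of $\R^n$.
\end{theorem}

Thus the variational problem $Q(u,\cdot)+(u,\cdot)=(f,\cdot)$ is locally regular on a generic domain, in all degrees. Also $\sum X_j^*X_j+1$ is hypoelliptic for generic complex vector fields, and Christ's example is exceptional among systems which span with two brackets. The next theorem shows that Kohn's phenomenon occurs in the $\db$-Neumann problem itself.

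\begin{theorem}
Let $n\ge4$ and $0\le\ell<n-3$. There is a smoothly bounded domain in $\C^n$, defined near the boundary point $0$ by a polynomial, with the following property. For the euclidean metric, $\Box$ on $(0,1)$-forms is hypoelliptic near $0$ with a finite loss of derivatives, and it loses more than $\ell$ derivatives at $0$.
\end{theorem}

For pseudoconvex real analytic boundaries, finite ideal type is equivalent to finite D'Angelo type ([K1], [DF], [D'A]). In Section 10 we show that Theorem A(a) is false if only finite D'Angelo type is assumed. We do not give a geometric criterion for \eqref{loss}, and we do not know whether $E$ itself is generically hypoelliptic when more than two brackets are needed.

The proofs use Kohn's ideals to construct cutoffs, rather than to produce a gain. We show that at frequency $1/h$ every microlocal cutoff can be changed by $O(h^\kappa)$, $\kappa>0$, so that it commutes with $\db$ modulo $O(h^\infty)$ near the characteristic variety. The correction is made one determinant at a time, running through the algorithm backwards. A single step is related to the balanced cutoffs of Tartakoff ([T], [DT], [BDKT]) and to $\db$-flat extension from a totally real manifold [HW]. Operators commuting with the Szeg\H o projection of a strictly pseudoconvex boundary occur in [BG]. Vector fields which nearly commute with $\db$ are used for global regularity in [B] and [BS], and cutoff functions whose gradients are multipliers are used in [K2] and [BPZ]. The mechanism of loss in Theorem E, a sublevel set with narrow exits, is adapted from examples of Journ\'e and Tr\'epreau [JT] for first order systems.

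\section{Notation}

We call the settings of Theorems A, B and C the \emph{boundary}, \emph{involutive} and \emph{general} cases. We work in a small coordinate neighborhood $U$ of $P$. Except in the boundary case there is no variable $r$, and terms containing it are to be omitted.

\smallskip
1. In the boundary case set $d=\db$, $m=n$, $t_j=\bar z_j$ for $j<n$, and $t_n=r$, where $r_{\bar z_n}(P)\ne0$. In the involutive case choose coordinate functions $t_1,\dots,t_m$ such that the $dt_j$ form a basis of $\mathcal V^*$. Let $L_1,\dots,L_m$ be the basis dual to the $dt_j$. These fields commute, since their brackets lie in their span and annihilate the $t_j$. We have $du=\sum dt_j\wedge L_ju$, where $L_j$ acts on the coefficients of $u$ in the basis $dt_J$. In the general case set $L_j=X_j$.

Let $p_j$ be the symbol of the part of $L_j$ which differentiates in $x$. Put
$$
H_j=L_j-\sum_k\frac{\partial p_j}{\partial x_k}\frac{\partial}{\partial\xi_k},\qquad F_0=r^2+{\sum}'|p_j|^2,
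$$
where $\sum'$ omits $j=n$ in the boundary case.

\smallskip
2. Fix $\xi\neq0$ and a small neighborhood $W$ of $(P,\xi)$ in the variables $(x,r,\xi)$. Let $h>0$ be a small parameter and let $\delta=1/10$. If $\varepsilon$ is a power of $h$, then $S_\varepsilon$ denotes the functions, depending on $h$, with $|\partial^\alpha a|\le C_\alpha\varepsilon^{-|\alpha|}$. Put $S=S_{h^\delta}$. A function is \emph{negligible} on a set, which may depend on $h$, if each of its derivatives is $O(h^\infty)$ uniformly there.

For $a\in S$ supported in a fixed compact subset of $W$ let
$$
\Op(a)=\varrho_0\,a(x,r,hD_x)\,\varrho_0,
$$
where $\varrho_0\in C_0^\infty(U)$ equals one near the projection of $\overline W$. It acts on coefficients in the basis $dt_J$. We also allow matrix symbols. These operators are uniformly bounded in $L^2$. Their products and adjoints are given by the usual expansions, with remainders which are $O(h^\infty)$ between any two tangential Sobolev spaces (see [Z, Ch.~4]). We write $\chi\prec\chi'$ if $\chi,\chi'\in C_0^\infty(W)$ and $\chi'=1$ near $\supp\chi$.

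\smallskip
3. A family of forms $u=u_h$ is \emph{tempered} if $\|u\|=O(h^{-C})$ for some $C$. If $\mathcal O\subset W$ is open, then $u\equiv0$ on $\mathcal O$ means that $\|\Op(\chi)u\|=O(h^\infty)$ for all $\chi\in C_0^\infty(\mathcal O)$.

\smallskip
4. We give $d$ its maximal domain, in $L^2(\Omega)$ or in $L^2(U)$. Then $D=d+d^*$ is self-adjoint on the space $\mathcal D=\Dom d\cap\Dom d^*$ of forms of all degrees. Moreover $D^2=\Box$ and $\|Du\|^2=Q(u,u)$.

In the boundary case let $\Op'(a)$, for scalar $a$, act on the coefficients in an orthonormal basis whose last element is a multiple of $\db r$. This preserves the boundary condition. We can write $D=\gamma(\partial_r+B)$, with $\gamma$ an invertible matrix and $B$ tangential. Hence
\begin{equation}\label{comm}
D\Op'(a)=\Op''(a)D+R_a,
\end{equation}
where $\Op''(a)=\gamma\Op'(a)\gamma^{-1}$, and $R_a=\gamma[B,\Op'(a)]$ has a symbol in $h^{-\delta}S$ which is negligible where $a$ is locally constant. Smooth forms are dense in $\mathcal D$ (see [Ho1]), so $\Op'(a)$ preserves $\mathcal D$. In the involutive case \eqref{comm} holds with $\Op'=\Op''=\Op$.

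\section{Cutoffs which commute with the vector fields}

In this section we carry out the main construction. First we put the hypothesis in a convenient form.

\begin{lemma}
If $W$ is small there are integers $M,N\ge1$ and smooth maps $g^i=(g^i_1,\dots,g^i_m)$, $1\le i\le N$, with the following property. Setting
$$
\Delta_i=\det(H_jg_l^i),\qquad F_i=F_0+|\Delta_1|+\dots+|\Delta_i|,
$$
we have $|g^i|^M\le CF_{i-1}$ and $F_N\ge C^{-1}$ on $W$.
\end{lemma}

\begin{proof}
Call a finite sequence $g^1,\dots,g^N$ a chain if $|g^i|^M\le CF_{i-1}$ near $(P,\xi)$ for some $M$. Let $I$ be the set of germs $f$ such that a power of $|f|$ is bounded by $CF_N$ for some chain. Chains can be concatenated, so $I$ is an ideal. It equals its real radical and contains $F_0$. It contains $\det(H_jg_l)$ whenever it contains the $g_l$. Under Definition 2 we therefore have $1\in I$, which is the assertion.

Consider the boundary case. We may assume that $F_0(P,\xi)=0$. For $j,l<n$ the function $H_j\bar p_l$ is the symbol of $[L_j,\bar L_l]$. Modulo $I$ it equals $c_{jl}\tau$, where $\tau(P,\xi)\neq0$. Also $H_jg=L_jg$ if $g=g(x)$, and $H_jr$ is $1$ for $j=n$ and $0$ otherwise. Taking $g_n=r$ we obtain the determinants of Definition 1, modulo $I$ and up to powers of $\tau$. By induction $I$ contains all of Kohn's ideals.
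\end{proof}

\begin{prop}
There exists $\kappa\in(0,\delta)$ with the following property. For each $a\in C_0^\infty(W)$ there is $\tilde a\in S$, supported in $\supp a$, such that $\tilde a-a\in h^\kappa S$ and such that the symbols of $[L_j,\Op(\tilde a)]$, which belong to $h^{-\delta}S$,
\begin{enumerate}
\item[{\rm1.}] are negligible on $\{F_0<h^\delta\}$, in the boundary and involutive cases;
\item[{\rm2.}] satisfy the estimates of $h^\kappa S$ on $\{F_0<h^\delta\}$, in the general case.
\end{enumerate}
\end{prop}

\begin{proof}
The coefficient of $\partial_r$ in $L_j$ is constant. Hence $[L_j,\Op(a)]$ has symbol $\nabla_ja$, where
$$
\nabla_j=H_j+\sum_{k\ge1}h^kR_{jk}
$$
and $R_{jk}$ is a differential operator of order $k+1$ with smooth coefficients. This series acts on our symbols modulo negligible ones. When the $L_j$ commute, so do the $\nabla_j$, by the Jacobi identity.

Define $\varepsilon_0=h^\delta$, $\varepsilon_{i-1}=\varepsilon_i^{5M}$, $\varepsilon_N=h^\kappa$, and $Z_i=\{F_i<\varepsilon_i\}$. For part 1 we construct, by descending induction on $i$, symbols $a_i$ supported in $\supp a$ such that
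$$
a_i-a\in h^\kappa S_{\varepsilon_i},\qquad \nabla_ja_i\ \text{is negligible on }Z_i .
$$
Then $\tilde a=a_0$. For small $h$ the set $Z_N$ is empty, and we take $a_N=a$. Suppose that $a_i$ is given, and write $\varepsilon,g,\Delta$ for $\varepsilon_i,g^i,\Delta_i$. On $G=\{|\Delta|>\varepsilon/8\}$ the matrix $(H_jg_l)$ has an inverse $(\beta_{lj})$ with entries in $\varepsilon^{-1}S_\varepsilon$.

We will correct $a_i$ by a power series in $g$. Introduce indeterminates $y=(y_1,\dots,y_m)$. Let $\mathcal F^k$ be the space of polynomials $\sum y^\alpha c_\alpha$ whose coefficients are defined on $G$, vanish outside $\supp a$, and satisfy $c_\alpha\in\varepsilon^{k-4|\alpha|}S_\varepsilon$. We work modulo negligible coefficients. An operator has \emph{weight} $w$ if it maps each $\mathcal F^k$ into $\mathcal F^{k+w}$. Thus $y_l$ has weight $4$ and $\partial/\partial y_l$ has weight $-4$. Differentiation of the coefficients and multiplication by $\beta_{lj}$ have weight $-1$. Since $h\le\varepsilon^{10}$, the factor $h$ has weight $10$.

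We lift a differential operator $T$ to an operator $\tilde T$ on polynomials by replacing each coordinate derivative $\partial$ by $\partial+\sum_l(\partial g_l)\,\partial/\partial y_l$. This preserves products, and $T(\Pi|_{y=g})=(\tilde T\Pi)|_{y=g}$ for every polynomial $\Pi$. So the $\tilde\nabla_j$ commute. The term $h^k\tilde R_{jk}$ has weight $10k-4(k+1)>0$. Therefore
$$
\nabla'_l:=\sum_j\beta_{lj}\tilde\nabla_j=\frac{\partial}{\partial y_l}+T_l,
$$
where $T_l$ has weight $-2$. Since $\tilde\nabla_j=\sum_l(H_jg_l)\nabla'_l$, we have
\begin{equation}\label{curl}
[\nabla'_l,\nabla'_{l'}]=\sum_j\big([T_l,\beta_{l'j}]-[T_{l'},\beta_{lj}]\big)\tilde\nabla_j=\sum_jC^j_{ll'}\nabla'_j,
\end{equation}
with $C^j_{ll'}$ of weight $-3$.

Suppose that $\Pi$ is a polynomial with $\omega_l:=\nabla'_l\Pi\in\mathcal F^k$ for all $l$. By \eqref{curl},
$$
\omega_{ll'}:=\frac{\partial\omega_{l'}}{\partial y_l}-\frac{\partial\omega_l}{\partial y_{l'}}\in\mathcal F^{k-3}.
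$$
Set $\Theta=\sum_ly_l\int_0^1\omega_l(ty)\,dt\in\mathcal F^{k+4}$. As in the proof of the Poincar\'e lemma,
$$
\frac{\partial\Theta}{\partial y_l}-\omega_l=\sum_{l'}y_{l'}\int_0^1t\,\omega_{ll'}(ty)\,dt\in\mathcal F^{k+1}.
$$
Also $T_l\Theta\in\mathcal F^{k+2}$. Hence $\nabla'_l(\Pi-\Theta)\in\mathcal F^{k+1}$.

We start with $\Pi=a_i$, for which $k=-2$, and repeat this step. We obtain $\Theta_k\in\mathcal F^k$, $k\ge2$, with
\begin{equation}\label{series}
\tilde\nabla_j(a_i-\Theta_2-\dots-\Theta_k)\in\mathcal F^{k-3}.
\end{equation}
The construction is local in $(x,r,\xi)$. On $G\cap Z_i$ the first $\omega_l$ are negligible, and so, by induction, is every $\Theta_k$.

Let $\theta$ be a smooth function on $\C$ which vanishes for $|\cdot|\le1/6$ and equals one for $|\cdot|\ge1/4$. Let $\sigma\in C_0^\infty(\C^m)$ equal one on the unit ball. Define
$$
a_{i-1}\sim a_i-\sum_{k\ge2}\theta(\Delta/\varepsilon)\,\sigma(g/\varepsilon^4)\,\Theta_k|_{y=g}.
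$$
The $k$th term lies in $\varepsilon^kS_{\varepsilon^4}$. So the asymptotic sum exists, is supported in $\supp a$, and satisfies $a_{i-1}-a\in h^\kappa S_{\varepsilon_{i-1}}$. On $Z_{i-1}$ we have $|g|\le C\varepsilon^5$, so $\sigma=1$ there. On $Z_{i-1}\cap\{|\Delta|>\varepsilon/4\}$ we also have $\theta=1$, and $\nabla_ja_{i-1}$ is negligible by \eqref{series}. The set $Z_{i-1}\cap\{|\Delta|<\varepsilon/2\}$ is contained in $Z_i$. There both $\nabla_ja_i$ and the correction are negligible. This completes the induction.

For part 2 we keep only the first correction, and no commutativity is needed. The inductive hypothesis is now that $H_ja_i$ satisfies the estimates of $h^\kappa S_{\varepsilon_i}$ on $Z_i$. With $H'_l=\sum_j\beta_{lj}H_j$ set
$$
a_{i-1}=a_i-\theta(\Delta/\varepsilon)\,\sigma(g/\varepsilon^4)\sum_lg_lH'_la_i .
$$
On $Z_{i-1}$ we have
$$
H_ja_{i-1}=(1-\theta)H_ja_i-\sum_lg_lH_j(\theta H_l'a_i).
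$$
The first term vanishes outside $Z_i$, and so is covered by the hypothesis. The second satisfies the estimates of $\varepsilon S_{\varepsilon^4}$. Finally $(\nabla_j-H_j)a_0\in h^{1-2\delta}S$.
\end{proof}

From now on we write $A_a=\Op(\tilde a)$. If $\chi$ is real and $\chi\prec\chi'$, then for tempered $u,v$
\begin{equation}\label{square}
(A_{\chi^2}u,v)=(\Op(\chi)u,\Op(\chi)v)+O\big(h^\kappa\|\Op(\chi')u\|\,\|\Op(\chi')v\|\big)+O(h^\infty).
\end{equation}

\section{Microlocal hypoellipticity}

In this section and the next we treat the boundary and involutive cases. Fix an open set $\mathcal O\subset W$.

\begin{defin}
A tempered family $w$ is \emph{concentrated} if $\|\Op(b)w\|=O(h^\infty)$ for every matrix symbol $b\in S$ which is supported in a fixed compact subset of $\mathcal O$ and is negligible on $\{F_0<h^\delta\}$.
\end{defin}

\begin{lemma}
Let $w$ be a finite column of tempered families in $\mathcal D$, with $Dw$ tempered. Suppose that $Dw\equiv\Lambda w$ on $\mathcal O$, where $\Lambda=\Lambda_h$ is a bounded family of constant matrices. Then $w$ is concentrated.
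\end{lemma}

\begin{proof}
For $v\in\mathcal D\cap H^1$ supported in a fixed compact subset of $U$ we have
\begin{equation}\label{basic}
\|rv\|_1^2+\sum\|L_jv\|^2\le C\big(\|Dv\|^2+\|v\|\,\tn{v}_1\big).
\end{equation}
In the involutive case this holds because the principal symbol of $D^2$ is scalar and is a positive hermitian form in the $p_j$. In the boundary case the Morrey--Kohn--H\"ormander formula (see [FK]) bounds $\sum\|L_jv\|^2$ by $C(\|Dv\|^2+\|v\|^2+\int_{b\Omega}|v|^2)$, whatever the Levi form. The boundary integral is at most $C\|v\|\,\|v\|_1$, and $\|v\|_1\le C(\|Dv\|+\tn v_1)$. The bound for $rv$ is G\aa rding's inequality, since $rv$ vanishes on $b\Omega$.

Given $b$, choose symbols $\theta_k=\chi_k\psi_k(F_0/h^\delta)$, $k\ge0$, supported in $\mathcal O\cap\{F_0>h^\delta/4\}$. We require that $\theta_{k+1}=1$ near $\supp\theta_k$ and that $\theta_0=1$ near $\supp b\cap\{F_0\ge h^\delta/2\}$. Put $w_k=\Op'(\theta_k)w$. The inequalities which follow hold modulo $O(h^\infty)$. The identity
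$$
\theta_{k+1}=\frac{\theta_{k+1}r}{F_0}\,r+{\sum}'\frac{\theta_{k+1}\bar p_j}{F_0}\,p_j
$$
has coefficients in $h^{-\delta}S$, and so
$$
\|w_k\|\le Ch^{-\delta}\Big(\|rw_k\|+{\sum}'\|hL_jw_k\|\Big)+Ch^{1-2\delta}\|w_k\|.
$$
The tangential frequencies of $w_k$ are comparable to $1/h$. By \eqref{basic} the expression in parentheses is therefore at most $C(h\|Dw_k\|+h^{1/2}\|w_k\|)$. By \eqref{comm} and the hypothesis, $\|Dw_k\|\le Ch^{-\delta}\|w_{k+1}\|$. Hence $\|w_k\|\le Ch^{1-2\delta}\|w_{k+1}\|$. Iterating, we get $\|w_0\|=O(h^\infty)$. Finally $\Op(b)w=\Op(b)w_0+O(h^\infty)$.
\end{proof}

In the rest of this section $A$ stands for $A_{\chi^2}$, with an arbitrary real $\chi\in C_0^\infty(\mathcal O)$, and $\approx$ denotes equality modulo $O(h^\infty)$.

\begin{lemma}
{\rm1.} Let $u\in\Dom d$ and $v\in\Dom d^*$, with $u,du,v,d^*v$ tempered. If $u$ or $v$ is concentrated, then $(A\,du,v)\approx(Au,d^*v)$.

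{\rm2.} If $w_1,w_2$ are tempered and $(Aw_1,w_1)+(Aw_2,w_2)\approx0$ for all $A$, then $w_1\equiv w_2\equiv0$ on $\mathcal O$.
\end{lemma}

\begin{proof}
The operator $[d,A]=\sum dt_j\wedge[L_j,A]$ is bounded for each $h$, so $A$ preserves $\Dom d$. The difference of the two sides in part 1 is $-([d,A]u,v)$. By Proposition 1, both $h^\delta[d,A]$ and its adjoint have symbols as in Definition 3. This proves part 1. For part 2, \eqref{square} gives
$$
\sum\|\Op(\chi)w_i\|^2\le Ch^\kappa\sum\|\Op(\chi')w_i\|^2+O(h^\infty),
$$
and we iterate along a sequence $\chi\prec\chi'\prec\cdots$ in $C_0^\infty(\mathcal O)$.
\end{proof}

\begin{defin}
Let $0\le c=c_h\le1$. A family $u\in\mathcal D$ of degree $q$ is an \emph{approximate solution} of $(\Box+c)u=f$ on $\mathcal O$ if there is $v\in\mathcal D$ such that $u,Du,v,Dv$ are tempered and $Du\equiv v$, $Dv+cu\equiv f$ on $\mathcal O$.
\end{defin}

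We denote by $v^\pm$ the components of $v$ of degree $q\pm1$. Then
$$
du\equiv v^+,\qquad d^*u\equiv v^-,\qquad dv^-+d^*v^++cu\equiv f .
$$

\begin{prop}
If $u$ is an approximate solution of $(\Box+c)u=0$ on $\mathcal O$, then $Du\equiv0$ and $\sqrt c\,u\equiv0$ on $\mathcal O$.
\end{prop}

\begin{proof}
By Lemma 2, $u$ and $v^\pm$ are concentrated. Since $d^2=0$, Lemma 3 gives
$$
(A\,dv^-,d^*v^+)\approx0,\qquad (A\,dv^-,u)\approx(Av^-,v^-).
$$
Pairing $A\,dv^-$ with $dv^-+d^*v^++cu\equiv0$, we obtain
$$
(A\,dv^-,dv^-)+c(Av^-,v^-)\approx0 .
$$
Thus $dv^-\equiv0$. It follows that $(Av^-,v^-)\approx0$, so $v^-\equiv0$. Now we pair $Au$ with $d^*v^++cu\equiv0$ and obtain $(Av^+,v^+)+c(Au,u)\approx0$. Hence $v^+\equiv0$ and $\sqrt c\,u\equiv0$.
\end{proof}

\begin{prop}
Let $u$ be an approximate solution of $\Box u=0$ on $\mathcal O$. If the equation $\Box\phi=u$ has an approximate solution on $\mathcal O$, then $u\equiv0$ on $\mathcal O$.
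\end{prop}

\begin{proof}
Let $v$ be the family associated with $\phi$ by Definition 4. We have $Dv\equiv u$, and $Du\equiv0$ by Proposition 2. So $u$ and $v$ are concentrated. Since $u\equiv dv^-+d^*v^+$,
$$
(A\,dv^-,dv^-)\approx(A\,dv^-,u)-(A\,dv^-,d^*v^+)\approx(Av^-,d^*u)\approx0 .
$$
Hence $u\equiv d^*v^+$, and $(Au,u)\approx(A\,du,v^+)\approx0$.
\end{proof}

\section{Proof of Theorems A and B}

We now turn these statements into estimates. Let $\chi\prec\chi'\prec\chi''$, and let $\mathcal O$ be a neighborhood of $\supp\chi$ on which $\chi'=1$.

\begin{lemma}
Let $u\in\Dom\Box$ have degree $q$, let $0<c\le1$, and let $f=(\Box+c)u$. Then for every $k$
\begin{equation}\label{dyadic}
c\|\Op(\chi)u\|\le C\|\Op(\chi')f\|+C_kh^k(\|u\|+\|f\|),
\end{equation}
with constants independent of $u$, $c$ and $h$.
\end{lemma}

\begin{proof}
Let $\|u\|+\|f\|\le1$. Put $\phi=(\Box+c)^{-1}\Op(\chi')f$ and $w=c(u-\phi)$. Then $c\|\phi\|\le\|\Op(\chi')f\|$. For any choice of $u$ and $c$ as functions of $h$, the family $w$ is an approximate solution of $(\Box+c)w=0$ on $\mathcal O$. By Proposition 2, $\sqrt c\,\|\Op(\chi)w\|\le C_kh^{2k}$. The constant is uniform, since for each $h$ we may choose $u$ and $c$ so as nearly to maximize the left side. This proves \eqref{dyadic} when $c\ge h^k$, and otherwise \eqref{dyadic} is trivial.
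\end{proof}

\begin{lemma}
Suppose that \eqref{loss} holds in $U$. If $f$ is tempered and of degree $q$, then $\Box\phi=f$ has an approximate solution on $\mathcal O$ with
$$
\|\phi\|\le Ch^{-2\nu}\|\Op(\chi')f\|+O(h^\infty).
$$
\end{lemma}

\begin{proof}
Let $f_1=\Op(\chi')f$, so that $\tn{f_1}_\nu\le Ch^{-\nu}\|f_1\|+O(h^\infty)$. Let $\mathcal D_U$ be the closure in $\mathcal D$ of the forms of degree $q$ with compact support in $U$. By density \eqref{loss} holds on $\mathcal D_U$. There is $\phi_1\in\mathcal D_U$ with
$$
Q(\phi_1,\psi)+e^{-1/h}(\phi_1,\psi)=(f_1,\psi),\qquad\psi\in\mathcal D_U .
$$
Taking $\psi=\phi_1$ and using \eqref{loss}, we get
$$
\tn{\phi_1}_{-\nu}+\|D\phi_1\|+e^{-1/(2h)}\|\phi_1\|\le C\tn{f_1}_\nu .
$$
Set $\phi=\Op'(\chi'')\phi_1$ and $v=\Op''(\chi'')^*D\phi_1$. Then $\phi$ satisfies the stated bound. By \eqref{comm}, $D\phi$ is tempered and $D\phi\equiv v$ on $\mathcal O$. Let $\psi\in\mathcal D$ be arbitrary. Since $d^2=0$, only the component of degree $q$ of $\Op'(\chi'')\psi$ contributes to $(D\phi_1,D\Op'(\chi'')\psi)$. Hence, by \eqref{comm},
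$$
(v,D\psi)=(f_1-e^{-1/h}\phi_1,\Op'(\chi'')\psi)-(D\phi_1,R_{\chi''}\psi).
$$
As $D$ is self-adjoint, this shows that $v\in\mathcal D$, that $Dv$ is tempered, and that $Dv\equiv f$ on $\mathcal O$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorems {\rm A} and {\rm B}]
In Theorem B we first replace the distribution $u$ by $\Op(\chi'')u$. This is a tempered family in $C_0^\infty(U)$, and it satisfies the same equation modulo $O(h^\infty)$ near $\supp\chi'$.

In case (a) let $f=(\Box+1)u$ and $\nu=0$. In case (c) let $f=\Box u$. We claim that
\begin{equation}\label{final}
\|\Op(\chi)u\|\le Ch^{-2\nu}\|\Op(\chi')f\|+O(h^\infty).
\end{equation}
In case (a) this is Lemma 4. In case (c) take $\phi$ from Lemma 5. Then $w=u-\phi$ is an approximate solution of $\Box w=0$ on $\mathcal O$. Lemma 5, applied to $w$, verifies the hypothesis of Proposition 3. Thus $w\equiv0$, which gives \eqref{final}.

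Suppose that $f\in H^{s+2\nu}$ near $P$, and take $W$ small. Then $h^{-s-2\nu}\|\Op(\chi')f\|$ is square summable over $h=2^{-j}$. By \eqref{final}, so is $h^{-s}\|\Op(\chi)u\|$. We cover $\{P\}\times\{1/2\le|\xi|\le2\}$ by finitely many open sets on each of which such a $\chi$ equals one. The Littlewood--Paley decomposition then gives $\tn{\varrho u}_s<\infty$ for a cutoff function $\varrho$ equal to one near $P$. The boundary is noncharacteristic for $\Box$, so the equation yields the normal derivatives (see [Ho3, Theorem B.2.9]). Thus $u\in H^s$ near $P$. The hypotheses also hold at all nearby points of the boundary, or of $U$ in Theorem B. This proves (a) and (c).

In case (b) Proposition 2 gives $Du\equiv0$. So $Du$ has all tangential derivatives in $L^2$ near $P$, and the equation $D(Du)=\Box u$ yields the normal ones.
\end{proof}

\section{Proof of Theorem C}

Let $u$ be a distribution and let $f=(E+c)u$, where $c$ is $1$ or $0$. All inequalities in this section hold modulo $O(h^\infty)$. For real $\chi\prec\chi'$ put
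$$
\mathcal N(\chi)=\|\Op(\chi)u\|+\sum\|\Op(\chi)X_ju\| .
$$
Let $A$ be $A_\chi$ or $A_{\chi^2}$. By part 2 of Proposition 1, the symbol of $[X_j,A]$ is the sum of a symbol in $h^\kappa S$ and a symbol in $h^{-\delta}S$ supported in $\{F_0\ge h^\delta/2\}$. The latter has the form $\sum_kq_kp_k$ with $q_k\in h^{-2\delta}S$. Its operator is $-ih\sum\Op(q_k)X_k$, up to an operator with symbol in $h^{1-3\delta}S$. Hence
\begin{equation}\label{small}
\|[X_j,A]u\|\le Ch^\kappa\mathcal N(\chi').
\end{equation}
With $A=A_{\chi^2}$ we have
$$
(Au,f)=\sum(AX_ju,X_ju)+c(Au,u)+\sum([X_j,A]u,X_ju).
$$
By \eqref{square} and \eqref{small} it follows that
\begin{equation}\label{energy}
\begin{split}
\sum\|\Op(\chi)X_ju\|^2+c\|\Op(\chi)u\|^2\le{}& C\mathcal N(\chi)\|\Op(\chi')f\|\\
&+Ch^\kappa\big(\mathcal N(\chi')^2+\|\Op(\chi')f\|^2\big).
\end{split}
\end{equation}
When $c=1$ this gives
\begin{equation}\label{step}
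\mathcal N(\chi)\le C\|\Op(\chi')f\|+Ch^{\kappa/2}\mathcal N(\chi').
\end{equation}
Iterating with intermediate cutoffs we obtain \eqref{final} with $\nu=0$, and we conclude as before.

Now let $c=0$, and suppose that the brackets of length at most three span. One of them, $Y$, has nonzero symbol at $(P,\xi)$. Let $w=A_\chi u$ and $e=\|w\|+\sum\|X_jw\|$. If $W$ is small, G\aa rding's inequality gives $\|w\|^2\le Ch|(Yw,w)|$. Any $v$ with frequencies $O(1/h)$ satisfies
$$
\|X_j^*v\|^2=\|X_jv\|^2+([X_j,X_j^*]v,v)\le\|X_jv\|^2+Ch^{-1}\|v\|^2 .
$$
Thus $\|X_k^*w\|\le Ch^{-1/2}e$. Commuting the two factors gives $\|X_jX_k^*w\|\le Ch^{-1}e$. Therefore $\|X_j^*X_k^*w\|\le Ch^{-1}e$. We expand $Y$ into products of the $X_i$ and move all factors but the last to the other side of $(Yw,w)$. This yields $\|w\|^2\le Ce\sum\|X_iw\|$, and so $\|w\|\le C\sum\|X_iw\|$. By \eqref{small},
$$
\|\Op(\chi)u\|\le C\sum\|\Op(\chi)X_ju\|+Ch^\kappa\mathcal N(\chi').
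$$
Together with \eqref{energy} this again gives \eqref{step}, and Theorem C is proved.

\section{Proof of Theorem D}

We run the algorithm on spaces of jets, where it is algebraic, and show that each step raises the codimension. There are three cases.

\smallskip
1. \emph{Vector fields.} Let $J^s$ be the space of pairs consisting of an $s$-jet of an $m$-tuple and a covector $\xi$. The total derivatives $\hat H_j$ corresponding to the $H_j$ take functions on $J^s$ to functions on $J^{s+1}$, and polynomials to polynomials. Let $\Sigma_0=\{p_1=\dots=p_m=0\}\subset J^0$. Let $\Sigma_{k+1}\subset J^{k+1}$ consist of the points over $\Sigma_k$ at which the vectors $(\hat H_jg)_j$, with $g$ a polynomial vanishing on $\Sigma_k$, fail to span $\C^m$. Let $\Gamma$ be the Zariski open set where $\xi\ne0$ and the $X_j$ are linearly independent over $\C$.

\smallskip
2. \emph{Boundaries.} Let $J^s$ be the space of $s$-jets of a real function $r$ on $\C^n$. Let $\Gamma=\{r_{z_n}\neq0\}$ and $m=n-1$, and let $\hat H_j$ be the total derivative along $X_j=r_{\bar z_n}\partial_{\bar z_j}-r_{\bar z_j}\partial_{\bar z_n}$. We begin with $\Sigma_2=\{r=\det(c_{jl})=0\}$. In defining $\Sigma_{k+1}$ we add the columns of the Levi matrix to the vectors $(\hat H_jg)_j$.

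\smallskip
3. \emph{Rigid boundaries} $\Re w+\varphi(z)=0$, $z\in\C^m$. We proceed as in case 2, with the jets of $\varphi$, with $X_j=\partial_{\bar z_j}$, with $\Sigma_2=\{\det(c_{jl})=0\}$, and with $\Gamma$ the whole space.

\smallskip
By induction and the \L ojasiewicz inequality, a polynomial vanishing on $\Sigma_k$ pulls back to an element of $I_k$. So the algorithm terminates at any point whose jet lies in $\Gamma\setminus\Sigma_k$.

\begin{lemma}
If $\Sigma_k\cap\Gamma$ is not empty, then $\Sigma_{k+1}\cap\Gamma$ has larger codimension than $\Sigma_k\cap\Gamma$.
\end{lemma}

\begin{proof}
Suppose not. Outside a subset of smaller dimension, $\Sigma_k\cap\Gamma$ is a manifold whose conormal spaces are spanned by differentials of polynomials vanishing on $\Sigma_k$. So $\Sigma_{k+1}$ contains a nonempty open subset $V_{k+1}$ of the preimage of this manifold. After shrinking $V_{k+1}$, its projections $V_s\subset J^s$ are manifolds and the maps $V_{s+1}\to V_s$ are submersions.

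At each point of $V_{s+1}$ let
$$
K_s=\Big\{u\in\C^m:\ \sum u_j\hat H_jg=0\ \text{for all smooth $g$ vanishing on }V_s\Big\}.
$$
In case 1 put $s_0=0$. In cases 2 and 3 put $s_0=1$, redefine $K_1$ to be the null space of the Levi form, and intersect the later $K_s$ with it. In all cases set $K_{s_0-1}=\C^m$. The $K_s$ decrease, and $K_k\ne0$ because $V_{k+1}\subset\Sigma_{k+1}$. After shrinking again they have constant dimensions $e_s$. Fix a point of $V_{k+1}$ and a vector $u^0\neq0$ in $K_k$ at that point. Then $Y=\sum u^0_jX_j\ne0$.

Let $N_s$ be the space of restrictions to the fiber of $J^s\to J^{s-1}$ of the complex conormals of $V_s$ at our point. Since $V_{k+1}$ is open in a preimage, $N_{k+1}=0$. We will reach a contradiction by proving that
\begin{equation}\label{dim}
\dim N_{s+1}\ge e_s,\qquad s_0\le s\le k .
\end{equation}

We use the following observation. \emph{Let $\mu=(\mu_j)$ be a smooth vector function on $J^{s+1}$ which annihilates $K_s$ along $V_{s+1}$ and annihilates $K_{s-1}$ at our point. Then the fiber differential of $\sum u_j^0\mu_j$ belongs to $N_{s+1}$.} To see this, extend $u^0$ to a section $u$ of $K_s$ and differentiate $\sum u_j\mu_j=0$ along a fiber of $V_{s+1}\to V_s$. The space $K_{s-1}$ is constant on that fiber and contains $u$. So it contains the derivative of $u$, and the terms involving this derivative vanish.

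Let $s=s_0$. In case 1 take $\mu_j=\hat H_j\sum_lb_l\bar p_l$, and in the other cases take $\mu_j=\sum_lc_{jl}b_l$, with $b\in\C^m$ constant. These vectors annihilate $K_{s_0}$. Hence they vanish at our point for all $b$ in a subspace of dimension at least $e_{s_0}$. In case 1 the part of $\sum u_j^0\mu_j$ containing derivatives of the $\bar X_l$ is $\sum b_l\,\xi\cdot Y(\bar X_l)$. In the other cases $\sum u^0_j\mu_j$ is the complex Hessian evaluated on $Y$ and $\sum b_l\bar X_l$. In each case the fiber differential is injective in $b$. This proves \eqref{dim} for $s=s_0$.

Let $s>s_0$, and take $\mu_j=\hat H_jg$ with $g$ vanishing on $V_s$. The requirement that $\mu$ annihilate $K_{s-1}$ at our point imposes at most $e_{s-1}-e_s$ linear conditions on $dg$. Fiber differentials are symmetric tensors, with values in a fixed vector space. That of $\sum u_j^0\hat H_jg$ is the symmetric product of $Y$ with that of $g$. Multiplication by $Y$ is injective, so $\dim N_{s+1}\ge\dim N_s-(e_{s-1}-e_s)$. Now \eqref{dim} follows by induction.
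\end{proof}

For boundaries choose $k$ so that $\Sigma_k\cap\Gamma$ has codimension greater than $2n$. Do the same with each $z_i$ in the role of $z_n$. By Thom's transversality theorem, the jets of a dense set of defining functions avoid these semialgebraic sets. The condition that at each boundary point the jet lie in one of the $n$ sets $\Gamma\setminus\Sigma_k$ is open, by compactness.

For vector fields, consider the part of $\Sigma_0$ where $\xi\neq0$ and the $X_j$ are dependent. If $m<n$ it has codimension $2m+2(n-m)$, and otherwise it has codimension $2m$. So for large $k$ the set $\Sigma_k\cap\{\xi\ne0\}$ has codimension at least $2n$. Dependent points of $\Sigma_0$ may be added to it without affecting this bound. The resulting set is conic in $\xi$, so its projection to the jets of $m$-tuples is closed and has codimension at least $n+1$. An open dense set of $m$-tuples avoids this projection. This proves Theorem D.

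Prescribing a finite jet is a condition of finite codimension. Case 3 of Lemma 6 therefore gives the following.

\begin{lemma}
Given a real polynomial $\varphi_0$ on $\C^m$ with $\varphi_0(0)=0$ and an integer $k\ge1$, there is a real polynomial $\varphi=\varphi_0+O(|z|^k)$ such that $\{\Re w+\varphi(z)=0\}$ has finite ideal type at $0$.
\end{lemma}

\section{Loss of derivatives (part I)}

In this section we define the domains of Theorem E and prove that $\Box$ is hypoelliptic. Let $m=n-2$, and write points of $\C^n$ as $(z,\zeta,w)\in\C^m\times\C\times\C$. Choose $\ell_1$ with $\ell<\ell_1<m-1$. Then choose an integer $N\ge2$, and after it an integer $K\ge N$, so large that $\eta=m/N$ and $\eta'=(N-1)(m-1)/K$ satisfy
\begin{equation}\label{eta}
\eta<\ell_1-\ell,\qquad 2\eta+\eta'<m-1-\ell_1 .
\end{equation}
Let $F=(z_1^N-z_m^N,\dots,z_{m-1}^N-z_m^N)$. By Lemma 7 there is a real polynomial $\psi=|z|^{2K}+O(|z|^{2K+1})$ such that $\varphi=|F|^2-\psi$ defines a rigid boundary of finite ideal type at $0$. Let $\Omega$ be a smoothly bounded domain which is given near $0$ by
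$$
r=\Re w+\varphi(z)-|\zeta|^2<0 .
$$
Its Levi matrix is that of $\varphi$ with one more diagonal entry, $-1$. So $0$ has finite ideal type. By Theorem A(c), the first assertion of Theorem E follows from the next proposition.

\begin{prop}
For some $\nu$ the estimate \eqref{loss} holds near $0$ for $(0,1)$-forms.
\end{prop}

\begin{proof}
Use the coordinates $z,\zeta,r$ and $t=\Im w$, and the basis $d\bar z_j,d\bar\zeta,\db r$. After a Fourier transformation in $t$, with dual variable $\lambda$, the dual vector fields become
$$
\partial_{\bar z_j}+\lambda\varphi_{\bar z_j},\qquad\partial_{\bar\zeta}-\lambda\zeta,\qquad\partial_r-\lambda .
$$
So $\db$ becomes the tensor product of three complexes. We realize the first two on small balls, as the closures of their restrictions to compactly supported forms. We realize the third on $(-1,0)$, with domain the $H^1$ functions which vanish at $-1$. For the product inner product, the Laplacian of the tensor product is the sum of the three Laplacians (see [BL]).

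If $\lambda\le1$, then $\partial_r-\lambda$ has a uniformly bounded inverse. So the third Laplacian is bounded below in both degrees.

Let $\lambda\ge1$. Integration by parts gives $\|(\partial_{\bar\zeta}-\lambda\zeta)f\|^2\ge2\lambda\|f\|^2$. To treat the first complex, with differential $d_\lambda$, let
$$
Y=\sum_j\Big(\prod_{i\ne j}z_i^{N-1}\Big)\frac{\partial}{\partial z_j}.
$$
This field is holomorphic and has divergence zero, and $YF=0$. The operator $T=\bar Y+\lambda\bar Y(\varphi)$ therefore satisfies $[T^*,T]=2\lambda V$, where $V=Y\bar Y\psi$. Near $0$ the function $\psi$ is strictly plurisubharmonic except at $0$. So $V$ is a nonzero polynomial which is nonnegative on our ball, and
$$
\int V|f|^2\le\|Tf\|^2\le C\|d_\lambda f\|^2
$$
for compactly supported functions $f$. Also $\|f\|_1\le C(\|d_\lambda f\|+\lambda\|f\|)$. The measure of $\{V<\tau\}$ is bounded by a positive power of $\tau$. By the H\"older and Sobolev inequalities there is thus $\alpha>0$ with
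$$
\|f\|^2\le C\tau^{-1}\|d_\lambda f\|^2+C\tau^\alpha\big(\|d_\lambda f\|^2+\lambda^2\|f\|^2\big).
$$
Taking $\tau$ to be a small multiple of $\lambda^{-2/\alpha}$, we get $\|f\|\le C\lambda^\nu\|d_\lambda f\|$ with $\nu=1/\alpha$.

Each component of total degree one has degree zero in $z$ or in $\zeta$. Hence, in degree one and for all $\lambda$,
$$
\|u\|^2\le C(1+\lambda^2)^\nu\big(\|du\|^2+\|d^*u\|^2\big).
$$
Such an inequality says that the complex is exact in this degree, and it bounds the minimal solutions for the two adjacent differentials. So it persists, with another $C$, under a uniformly equivalent change of inner products. The euclidean inner product is independent of $t$ and is such a change. The Fourier transform of a smooth form in $\Dom\db^*$ supported near $0$ lies in the domain of $d$. By integration by parts it lies in the domain of the euclidean adjoint. Dividing by $(1+\lambda^2)^\nu$ and integrating in $\lambda$, we obtain \eqref{loss}.
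\end{proof}

\section{Loss of derivatives (part II)}

In this section we complete the proof of Theorem E. We first construct a nearly closed form and a nearly coclosed form which are far from orthogonal.

\begin{lemma}
There are smooth $(0,1)$-forms $u_h$ and $v_h$, with $v_h$ compactly supported in $\Omega$, such that for every $s\ge0$
$$
\|u_h\|_s\le C_sh^{-s},\qquad\|v_h\|\le C,\qquad|(u_h,v_h)|\ge C^{-1}h^\eta,
$$
$$
\|\db u_h\|^2\le Ch^{m-1-\eta'},\qquad\|\db^*v_h\|=O(h^\infty).
$$
If $\varrho=1$ near $0$, then $|(f,v_h)|\le Ch^s\|\varrho f\|_s+O(h^\infty)\|f\|$ for all $f$.
\end{lemma}

\begin{proof}
Let $g\in C_0^\infty(1,2)$ be real and nonzero, and let $G(w)=\int e^{\lambda w}g(\lambda)\,d\lambda$. On each half-plane $\Re w\le C$, the function $G$ and its derivatives are rapidly decreasing. Let $\sigma\ge0$ denote a radial cutoff function which equals one on the unit ball and is supported in the ball of radius two. Fix a small $a>0$ and put $R=h^{1/(2K)}$. Define
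$$
u_h=h^{-3/2}G(w/h)\,\sigma(w/a)\,\sigma(z/R)\,\sigma(\zeta/\sqrt h)\,d\bar\zeta .
$$
On its support $\Re w=r-|F|^2+O(h)$. So in $\Omega$ the factor $G(w/h)$ decreases rapidly in $(|t|+|r|+|F|^2)/h$. Integration in $t$, $r$ and $\zeta$ contributes $h^3$, and the bounds for $\|u_h\|_s$ follow. Modulo $O(h^\infty)$, only the factor $\sigma(z/R)$ contributes to $\db u_h$. The map $F$ is homogeneous of degree $N$ and has rank $m-1$ on $\{F=0\}\setminus\{0\}$. Hence
$$
\|\db u_h\|^2\le\frac{C}{R^2}\int_{R\le|z|\le2R}\Big(1+\frac{|F|^2}{h}\Big)^{-m}+O(h^\infty)\le CR^{2m-2}\Big(\frac h{R^{2N}}\Big)^{m-1},
$$
and the right side is $Ch^{m-1-\eta'}$.

Let $\omega$ be the holomorphic volume form of $\C^n$. Define $v_h$ by $(f,v_h)=\int f\wedge\beta_h$, where
$$
\beta_h=h^{-3/2}G(-w/h)\,\sigma(w/a)\,\sigma(z/h^{1/(2N)})\,\sigma(3+r/h)\ \db r\wedge d\bar z_1\wedge\dots\wedge d\bar z_m\wedge\omega .
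$$
On its support $-5h\le r\le-h$ and $\Re w=|\zeta|^2+O(h)$. So the support is a compact subset of $\Omega$ near $0$, and $G(-w/h)$ decreases rapidly in $(|t|+|\zeta|^2)/h$. Thus $\|v_h\|\le C$, and $v_h$ is $O(h^\infty)$ outside any neighborhood of $0$. Only $\sigma(w/a)$ contributes to $\db\beta_h$, so $\|\db^*v_h\|=O(h^\infty)$. For each $k$ we can write $G(-w/h)=(h\partial_t)^k\big(G_k(-w/h)\big)$, with $G_k$ of the same kind as $G$. Integration by parts in $t$ and interpolation give the last assertion of the lemma.

Finally, $d\bar\zeta\wedge\db r\wedge d\bar z_1\wedge\dots\wedge d\bar z_m\wedge\omega$ is a nonzero constant multiple of the volume form, and
$$
\int G(w/h)\,G(-w/h)\,dt=2\pi h\int g^2 .
$$
The factors $\sigma(w/a)$ may be dropped from $(u_h,v_h)$ with an error $O(h^\infty)$. The remaining integrations, in $r$, $\zeta$ and $z$, have a nonnegative integrand. They contribute at least a constant times $h\cdot h\cdot h^{m/N}$. This gives the lower bound.
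\end{proof}

Fix $s\ge n$. Suppose that $u\in H^s$ near $0$ whenever $u\in\Dom\Box$ is a $(0,1)$-form with $\Box u\in H^{s+\ell}$ near $0$. Let $\varrho'$ have small support and equal one near $0$. By Baire's theorem there is $\varrho$, equal to one near $0$, such that
\begin{equation}\label{baire}
\|\varrho u\|_s\le C\big(\|\varrho'\Box u\|_{s+\ell}+\|\Box u\|+\|u\|\big)
\end{equation}
whenever the right side is finite. Put $c=h^{\ell_1}$ and $\phi_h=c(\Box+c)^{-1}u_h$. The resolvent commutes with $\db$, and $\|\db^*(\Box+c)^{-1}\|\le c^{-1/2}$. So by \eqref{eta}
$$
|(u_h-\phi_h,v_h)|=|(\Box(\Box+c)^{-1}u_h,v_h)|\le Cc^{-1/2}\big(\|\db u_h\|+\|\db^*v_h\|\big)=o(h^\eta).
$$
Hence $|(\phi_h,v_h)|\ge C^{-1}h^\eta$ for small $h$.

Next we apply Lemma 4 to $\phi_h$, with a semiclassical parameter $h'\le h$. Since $c\ge(h')^{\ell_1}$, we get
$$
\|\Op_{h'}(\chi)\phi_h\|\le C\|\Op_{h'}(\chi')u_h\|+O\big((h')^\infty\big).
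$$
We sum over dyadic $h'\le h$ as in Section 5, and use $\|\phi_h\|\le C$ for the lower frequencies. This bounds the tangential norm of $\phi_h$ of order $s+\ell$, near $\supp\varrho'$, by $Ch^{-s-\ell}$. The equation $(\Box+c)\phi_h=cu_h$ gives the same bound for $\|\varrho'\phi_h\|_{s+\ell}$. Since $\Box\phi_h=c(u_h-\phi_h)$, it follows from \eqref{baire} that $\|\varrho\phi_h\|_s\le Ch^{\ell_1-s-\ell}$. By the last assertion of Lemma 8,
$$
C^{-1}h^\eta\le|(\phi_h,v_h)|\le Ch^{\ell_1-\ell}.
$$
This contradicts \eqref{eta} as $h\to0$, and Theorem E is proved.

\section{A point of finite D'Angelo type}

Here we show that Kohn's condition cannot be replaced by D'Angelo's.

\begin{prop}
There are a domain in $\C^3$, a hermitian metric, and a real analytic boundary point of finite D'Angelo type near which $\Box+1$ on functions is not hypoelliptic.
\end{prop}

\begin{proof}
Let $\tau=\Re z_2+|z_1|^2$, and let $\Omega$ be given near $0$ by $r=\Re w+\tau^2<0$. On a complex curve through $0$ in $b\Omega$, the harmonic function $\Re w$ would have a maximum at $0$. Then $w$ and $\tau$ would vanish on the curve. This is impossible, since $\{\tau=0\}\subset\C^2$ is strictly pseudoconvex. So $0$ has finite type (see [D'A]).

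Choose the metric so that $d\bar z_1,\db\tau,\db r$ are orthonormal near $0$. Its volume form is a constant multiple of the euclidean one. The dual fields include $L_1=\partial_{\bar z_1}-2z_1\partial_{\bar z_2}$ and $L_3=2\partial_{\bar w}$, and the boundary condition on functions is $L_3u=0$. Let $\varrho_1$ be a cutoff function with small support which equals one near $0$. Set $\varrho=\varrho_1-rL_3\varrho_1$, so that $L_3\varrho=0$ on $b\Omega$. Then
$$
u=\varrho\,e^{z_1+\bar z_1}(-w)^{3/2}
$$
belongs to $\Dom\Box$. Near $0$ we have $\db u=u\,d\bar z_1$ and $\Box u=-\bar L_1u=-u$. Thus $(\Box+1)u=0$ near $0$, while $u$ is not smooth there.
\end{proof}

\end{document}
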